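\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Sphere-Filling Cannon--Thurston Maps in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 10$ we construct a closed surface group acting discretely and faithfully on $\HH^n$ whose Cannon--Thurston map exists and sends the circle onto all of $\Sph^{n-1}$. Group invariant Peano curves of the kind found by Cannon and Thurston in $\Sph^2$ thus exist in every sphere of dimension at least nine. The quotient manifolds have bounded geometry, and the critical exponent is at most $13/4$ whatever the dimension.
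\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Cannon--Thurston maps of surface groups acting on $\HH^n$ for large $n$. We prove the following.

\medskip
\noindent{\bf Theorem \ref{main}:} {\it Let $n\geq 10$. There are a closed orientable surface $\Sigma$, a multicurve $\mu\subset\Sigma$ and a discrete faithful representation $\rho$ of $H=\pi_1(\Sigma)$ in $SO_0(n,1)$ with these properties.
\begin{enumerate}
\item The orbit map $H\to\HH^n$ extends continuously to $\partial H=\Sph^1$, and the extension $c:\Sph^1\to\Sph^{n-1}$ is onto.
\item Non-trivial elements carried by $\mu$ are parabolic. All other non-trivial elements are loxodromic, with translation lengths bounded away from zero.
\item The Poincar\'e series of $\rho(H)$ converges at the exponent $13/4$.
\end{enumerate}}
\medskip

A continuous extension as in (1) is called a Cannon--Thurston map. Property (2) is bounded geometry, in the sense used for pared manifolds in \cite{pared}. Earlier work on such maps includes the following.

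\begin{enumerate}
\item Cannon and Thurston \cite{CT} showed that the fiber of a closed hyperbolic 3-manifold fibering over the circle gives an equivariant Peano curve $\Sph^1\to\Sph^2$.
\item In $\HH^3$ existence was extended to bounded geometry by Minsky \cite{minsky}, Bowditch \cite{bowditch} and Mj \cite{pared}, and then to all finitely generated groups by Mj \cite{split,kl}.
\item For geometrically finite groups in any dimension the analogous result is due to Floyd \cite{floyd} and Tukia \cite{tukia}.
\item Baker and Riley \cite{BR} found a hyperbolic subgroup of a hyperbolic group with no Cannon--Thurston map. Dular \cite{dular} adapted their example to a closed surface group acting on some $\HH^n$; see also \cite{free} for free groups.
\end{enumerate}

Which parts of the three-dimensional theory survive in $\HH^n$ is a theme of the surveys \cite{kapovich} and \cite[Section 6]{icm}. By (4), there is no general existence theorem. That leaves the question of whether the original phenomenon occurs at all.

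\medskip
\noindent{\bf Question:} Can a discrete closed surface group in $SO_0(n,1)$, $n\geq4$, have a Cannon--Thurston map that fills $\Sph^{n-1}$?
\medskip

We know of no earlier example in any dimension $n\geq 4$. A surface subgroup of a convex cocompact group that is not a lattice, such as Dular's, has nowhere dense limit set. Theorem \ref{main} answers the question for $n\geq10$. Our argument does not reach $4\leq n\leq 9$, and it does not remove the parabolics along $\mu$.

\subsection{The construction in outline}

Start with a fibered hyperbolic 3-manifold group $P$. Deform it in $\HH^4$ until an element $a$ transverse to the fibration becomes parabolic. The fiber group $N$ has the same limit set as $P$, and near the fixed point of $a$ this set looks like a round circle. But $N$ contains no power of $a$, so the horoball at that point embeds in the quotient by $N$. Two such horoballs may therefore overlap as much as we like without forcing indiscreteness.

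We build $\Sigma$ from two copies of the fiber and some Fuchsian subsurfaces. The two limit sets are made to touch at one of these parabolic points, so that their convex hulls run together along a ray, the {\it wire}. A very small perturbation changes the far end of the wire. We arrange that it travels out through horoballs, returns to a prescribed geodesic in the first hull, and leaves again. The second limit set comes along with it and appears there as an almost round circle.

So an arbitrarily small change of the representation adds the orbit of a circle to the limit set. The boundary curve moves by little more than the largest diameter in that orbit. Next we exchange the two copies and attach circles to the circles just added. A random choice makes the successive diameters summable, while the circles become dense.

Several ingredients have precedents. Fiber subgroups were used to build exotic groups in $\HH^4$ by Kapovich and Potyagailo \cite{KP}. Gluing convex sets along their overlap follows Baker and Cooper \cite{BC}. The jump of limit sets under small perturbations is familiar from Kerckhoff and Thurston \cite{KT}. Passing to a limit of ever smaller perturbations is the scheme of Anosov and Katok \cite{AK}.

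\subsection{Outline of the paper}

Section 2 sets up a local-to-global principle for unions of convex sets. Section 3 constructs $\Sigma$ and the first representation. Section 4 proves the main technical result, Proposition \ref{absorb}, which adds circles to the limit set. Section 5 chooses the circles and proves the theorem. Section 6 compares the examples with those in dimension three.

\section{Preliminaries}

Fix $n\geq10$. We use the ball model with center $o$, and Euclidean distances on the closed ball. We identify a Lorentzian subspace of $\R^{n,1}$ with the totally geodesic subspace that it defines. Thus a geodesic is a 2-dimensional subspace, and a round circle bounds a 3-dimensional one.

\begin{defn}
A {\bf configuration} $\CC$ is a connected graph with a closed set $\Lambda_v\subset\Sph^{n-1}$ at each vertex $v$. Each set has at least two points, and sets at adjacent vertices meet. The {\bf piece} $K_v$ is the closed $1$-neighborhood of the convex hull of $\Lambda_v$. The {\bf contact} of an edge $vv'$ is $K_v\cap K_{v'}$.

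Let $Z$ be the disjoint union of the pieces, with a unit segment joining the two copies of each point of each contact. Give $Z$ its path metric $d_Z$, and let $f:Z\to\HH^n$ be the natural $1$-Lipschitz map. We call $\CC$ {\bf $(\lambda,s)$-regular} if
\begin{itemize}
\item[(R1)] $d_Z(z,z')\leq\lambda\, d(fz,fz')+\lambda$ for all $z,z'\in Z$;
\item[(R2)] each unit ball in $\HH^n$ meets at most $\lambda$ pieces;
\item[(R3)] $\mathrm{vol}(f(Z)\cap B(y,r))\leq\lambda e^{sr}$ for all $y\in f(Z)$ and $r\geq1$.
\end{itemize}
\end{defn}

If $\CC$ is regular, then $f(Z)$ is quasiconvex with a constant depending only on $\lambda$. Its set of accumulation points on the sphere is $X(\CC)=\overline{\bigcup_v\Lambda_v}$, which has Hausdorff dimension at most $s$ by (R3). An isometry of bounded translation length that preserves $f(Z)$ moves some point of $f(Z)$ by a bounded amount.

\begin{lemma}\label{small}
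Suppose that $\CC$ has at most three vertices, that they are pairwise adjacent, and that each $\Lambda_v$ lies in a round $3$-sphere. Then $\CC$ is $(\lambda,3)$-regular with $\lambda$ depending only on $n$.
\end{lemma}

\noindent{\bf Proof:} Let $y\in K_v$, $y'\in K_{v'}$ and $\zeta\in\Lambda_v\cap\Lambda_{v'}$. Some point of $[y,y']$ is uniformly close to both rays $[y,\zeta)$ and $[y',\zeta)$. Moving it a bounded distance towards $\zeta$ brings it into the contact. This proves (R1). The rest is clear. $\Box$

\begin{lemma}\label{attach}
Let $\CC$ be $(\lambda,s)$-regular with $s>1$. Add vertices carrying round circles, which bound planes $\Pi_i$. Join each to one old vertex whose convex hull contains a geodesic $\gamma_i\subset\Pi_i$. Put $W_i=f(Z)\cup\bigcup_{j\neq i}\Pi_j$. Suppose that each unit ball meets at most $D$ of the $\gamma_i$, and that
\begin{equation}\label{apart}
d(y,\gamma_i)\leq d(y,W_i)+D\qquad\text{for all }i\text{ and all }y\in\Pi_i .
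\end{equation}
Then the new configuration is $(\lambda',s)$-regular, with $\lambda'$ depending only on $\lambda,s,D$.
\end{lemma}

\noindent{\bf Proof:} Let $y\in\Pi_i$ and $y'\in W_i$. By (\ref{apart}), each of these points is within $d(y,y')+D$ of the old space, in the new path metric up to a constant. So (R1) follows from (R1) for $\CC$. A unit ball that meets the $i$th new piece and another piece is close to $\gamma_i$, which gives (R2).

The set $W_i$ is uniformly quasiconvex and contains $\gamma_i$. By (\ref{apart}), its nearest point projection to $\Pi_i$ is therefore close to $\gamma_i$. So for $y\in f(Z)$ the $i$th new piece meets $B(y,r)$ in volume $O(e^{r-d(y,\gamma_i)})$. The number of $\gamma_i$ within distance $t$ of $y$ is $O(e^{st})$. Summing gives (R3) for such centers. If $y\in\Pi_i$, replace it by the nearest point of $\gamma_i$. This increases distances to points of $W_i$ by at most a constant. $\Box$

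\medskip
A {\bf star} is a configuration of the following kind. Its central set lies in the boundary of a copy $U$ of $\HH^4$. The other sets are the circles of planes $\gamma_i\oplus\R v_i$, where $\gamma_i$ lies in the central hull and $v_i\perp U$. Each unit ball meets at most $D$ of the $\gamma_i$. For $i\neq j$, either $d(\gamma_i,\gamma_j)\geq1/D$ or the lines $\R v_i,\R v_j$ make an angle at least $1/D$. Projection to $U$ in the first case, and to $U\oplus\R v_j$ in the second, proves (\ref{apart}) with a larger constant. So {\it a star is $(\lambda,3)$-regular with $\lambda=\lambda(D)$.}

Let $\CC_m$ be a sequence of configurations and $z_m\in Z_m$. Move $f(z_m)$ to $o$ by an isometry. Suppose that for each $R$ boundedly many pieces come within $d_Z$-distance $R$ of $z_m$. Call a sequence of vertices or edges {\bf visible} if its pieces or contacts stay at bounded distance from $z_m$. After passing to a subsequence, we can list the visible vertices so that adjacency does not depend on $m$ and the sets converge in the Hausdorff topology. The limit configuration is a {\bf picture} of $\CC_m$ at $z_m$.

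Every path in a picture is approximated by paths in $Z_m$. Indeed, convex hulls vary continuously, and a point of a contact moves into the interior of both pieces when pushed slightly towards a common ideal point. In the other direction, pictures of a $(\lambda,s)$-regular configuration are $(\lambda',s)$-regular with $\lambda'=\lambda'(\lambda)$.

\begin{lemma}\label{ltg}
Suppose that every subsequence of $\CC_m$, with any base points, has pictures, and that all of these are $(\lambda,s)$-regular. Then for each $s'>s$ there is $\lambda'$ such that $\CC_m$ is $(\lambda',s')$-regular for all large $m$.
\end{lemma}

\noindent{\bf Proof:} Fix $L$. For large $m$, all pairs with $d_Z(z,z')\leq L$ satisfy $d_Z(z,z')\leq\lambda d(fz,fz')+\lambda+1$. Otherwise a picture would violate (R1). So almost shortest paths in $Z_m$ map to $L$-local quasigeodesics in $\HH^n$. For $L$ large in terms of $\lambda$ these are global quasigeodesics \cite[Chapter 3]{CDP}, which proves (R1).

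By (R1), all pieces meeting a fixed ball about $f(z_m)$ are visible. Hence (R2) passes from the pictures to $\CC_m$, and so does (R3) at any fixed radius, up to a constant factor. Let $\nu(r)$ be the supremum of the volumes in (R3). Quasiconvexity gives $\nu(r+r')\leq A\,\nu(r+A)\,\nu(r'+A)$, with $A$ independent of $m$. Thus $A\nu(r+2A)$ is submultiplicative in $r$. The bound at one large radius now gives (R3) with exponent $s'$. $\Box$

\section{The Initial Representation}

\subsection{A fibered group with accidental parabolics}

Write $\R^{n,1}=V\oplus E$ with $V\cong\R^{4,1}$, so that $\dim E\geq6$. Let $S$ be the 3-sphere that bounds $V$.

\begin{prop}\label{seed}
There are a torsion-free, Zariski dense, geometrically finite group $P_0<SO_0(V)$, with limit set $\Lambda$, and a homomorphism $\lev:P_0\to\mathbb Z$, the {\bf level}, with kernel $N_0$, such that:
\begin{itemize}
\item[(a)] $P_0$ is isomorphic to the fundamental group of a cusped finite volume hyperbolic $3$-manifold that fibers over the circle with fiber group $N_0$. The cusp groups of this manifold act on $S$ as rank two parabolic groups of translations.
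\item[(b)] $P_0$ has other parabolic elements, one of which is unipotent. All of these are loxodromic in the $3$-manifold and have non-zero level. Their fixed points have cyclic stabilizers.
\item[(c)] There is an equivariant continuous surjection $\partial N_0\to\Lambda$.
\item[(d)] Every subgroup that is geometrically finite in $\HH^3$ is a retract of a finite index subgroup of $P_0$.
\end{itemize}
\end{prop}

\noindent{\bf Proof:} Contract one edge of the dodecahedron. By Andreev's theorem \cite{andreev}, the result is a right-angled polyhedron in $\HH^3$ with one ideal vertex. Let $n_i\in\R^{3,1}$ be its outward unit normals, with $n_0$ belonging to a compact face. Let $t>1$ be the minimum of $|\langle n_0,n_i\rangle|$ over the other faces not adjacent to this one. Replace $n_0$ by $t^{-1}n_0+\sqrt{1-t^{-2}}\,e$, where $e\in V$ is a unit normal to $\R^{3,1}$.

The inner products are still $0$ for adjacent faces and at most $-1$ for other pairs. So the new normals define a discrete faithful action of the same reflection group on $\HH^4$ \cite{vinberg}. It has a finite sided fundamental polyhedron, so it is geometrically finite. It is irreducible, and therefore Zariski dense. The cusp group of the ideal vertex is unchanged. The new inner product $-1$ gives a unipotent element that is loxodromic in $\HH^3$. The stabilizer of each new parabolic point is virtually abelian and contains such a loxodromic element, so it is virtually cyclic.

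In a finite volume right-angled reflection group, geometrically finite subgroups are virtual retracts \cite{LR}. This gives (d). It also gives a torsion-free, orientation preserving normal subgroup of finite index in which every new parabolic has infinite order in homology. A further finite index subgroup $P_0$ fibers \cite{agol}. Fibered classes form an open cone, so we can choose one that is non-zero on each of the finitely many new cusps. This gives (a) and (b).

The Cannon--Thurston map of the fiber \cite{bowditch,pared} gives a surjection $\partial N_0\to\Sph^1\to\Sph^2$. The Floyd boundary of a geometrically finite group maps continuously and equivariantly onto its limit set, and for a lattice in $\HH^3$ this map is a homeomorphism \cite{floyd,tukia}. So $\Sph^2$ maps onto $\Lambda$, and (c) follows. $\Box$

\medskip
Parabolic points of $P_0$ are bounded. So if a rank two point is put at infinity, $\Lambda$ lies in a slab around a plane. If a rank one point is put at infinity, $\Lambda$ lies in a bounded neighborhood of a line.

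Write $\Sph^{n-1}=(\mathbb C\times\R^2\times\R^2\times\R^{n-7})\cup\{\infty\}$. Put $\xi=e^{i\pi/4}$ and $\eta=e^{3i\pi/4}$ in the first factor, and take
\[ S=\big((\xi+\R)\times\R^2\times0\times0\big)\cup\{\infty\}. \]
Let $\iota$ be inversion in the unit sphere, followed by the exchange of the two factors $\R^2$. Then $S\cap\iota S=\{\xi,\eta\}$. The tangent spaces of these spheres at $\xi$ are $\R\times\R^2\times0$ and $i\R\times0\times\R^2$, which are orthogonal. Hence
\begin{equation}\label{orth}
\iota V=(\eta,\xi)\oplus T,\qquad T\subset E,\quad\dim T=3,
\end{equation}
where $(\eta,\xi)$ denotes the geodesic with these endpoints.

Conjugate $P_0$ so that a puncture $x_0\in N_0$ is the translation $z\mapsto z+1$. The set $\Lambda$ is not mapped into itself by $z\mapsto z-\sqrt2$. Otherwise it would be invariant under all real translations, and then under $SO_0(V)$ by Zariski density. Orbits are dense in $\Lambda$, so some unipotent $a_0$ as in (b) has a fixed point $\alpha$ with $\alpha-\sqrt2\notin\Lambda$. After a translation we may assume that
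\[ \alpha=\xi,\qquad\eta\notin\Lambda . \]
Let $b_0$ be a conjugate of $a_0$ with fixed point $\beta\neq\alpha$.

By (d), cyclic subgroups of $P_0$ are separable. Choose decreasing normal subgroups $P^j$ of finite index with $\bigcap P^j=1$ and $\bigcap P^j\langle x_0\rangle=\langle x_0\rangle$. For each $j$ choose $k\geq j$ such that
\[ x=x_0^k,\qquad a=a_0^k,\qquad b=b_0^k \]
lie in $P^j$ and freely generate a group that is geometrically finite in $\HH^3$. Let $P<P^j$ be a finite index subgroup that retracts onto this group. Put $N=P\cap N_0$ and $F=\langle a,b\rangle$. Rescale the level so that $\lev a=\lev b=1$.

The retraction shows that the stabilizers of $\alpha$ and $\beta$ in $P$ are $\langle a\rangle$ and $\langle b\rangle$, and that $\alpha,\beta$ lie in different $P$-orbits. It also shows that the stabilizer of $\infty$ in $N$ is $\langle x\rangle$. No non-trivial element of $N$ fixes $\alpha$ or $\beta$.

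Only finitely many $P_0$-translates of the geodesic $(\alpha,\beta)$ come within distance $1$ of it without sharing an endpoint with it. So for large $j$:
\begin{equation}\label{corner}
\text{the $N$-translates of $(\alpha,\beta)$ are at mutual distance at least $1$.}
\end{equation}

Choose $\theta:F\to SO(E)$ with dense image, such that for $g\neq1$ the real eigenspaces of $\theta(g)$ have dimension at most one and meet $T$ trivially. Almost every homomorphism has these properties, since non-trivial word maps of a semisimple group are dominant \cite{borel}. Call a line in $E$ {\bf generic} if it is invariant under no $\theta(g)$ with $g\neq1$. All but countably many lines are generic, and so are all lines in $T$.

Extend $\theta$ to $P$ using the retraction and $\theta(x)=1$. From now on $g\in P$ acts on $V\oplus E$ as $g\oplus\theta(g)$. This changes neither its action on $S$ nor its translation length.

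\subsection{The surface group}

Let $\Delta$ be the principal congruence subgroup of level $k$ in $PSL_2(\mathbb Z)$. It acts on the circle $\R\cup\{\infty\}\subset\mathbb C\cup\{\infty\}$, and trivially in the normal directions. We place $o$ in its invariant plane. The stabilizers in $\Delta$ of the inequivalent cusps $\infty$ and $0$ are $\langle x\rangle$ and $\langle\iota x\iota\rangle$.

Glue the surface of $N$ to that of $\Delta$ at $\infty$, and glue a second copy $N'$ at $0$. Close every other puncture with a one-holed torus, called a {\bf cap}. The result is a closed orientable surface $\Sigma$, cut into subsurfaces by a multicurve $\mu$. Its fundamental group $H$ acts on the Bass--Serre tree of $\mu$.

To represent a cap of $N$, move its puncture to infinity by an element of $SO_0(V)$. The puncture then acts as a translation of $S\setminus\{\infty\}$ composed with a rotation of $E$. Choose a line in $S$ parallel to the translation, at a large distance $D$ from the slab containing $\Lambda$. Let a once-punctured torus group act on this line, with the translation as its commutator. Multiply this action by a homomorphism to the pointwise stabilizer $SO(n-2)$ of the line, chosen to supply the rotation. This is possible since every element of $SO(n-2)$ is a commutator \cite{goto}. Treat the caps of $\Delta$ in the same way, using a parallel line at distance $D$.

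For $w\in F$, let $\tau_w$ be the translation that takes $w\alpha$ to $\xi$. It preserves $V$, is trivial on $E$ and commutes with $x$. For $w,w'\in F$ define a representation $\rho_{w,w'}$ of $H$ as follows:
\begin{itemize}
\item $\Delta$ and its caps act as above;
\item $N$ and its caps are conjugated by $\tau_w$;
\item $N'$ and its caps are conjugated by $\iota\tau_{w'}$.
\end{itemize}
We only use pairs with $\eta\notin\tau_w\Lambda$ and $\eta\notin\tau_{w'}\Lambda$. The limit sets of $N$ and $N'$ then meet exactly in $\xi$.

The configuration $\CC(w,w')$ has the vertices of the Bass--Serre tree, each carrying the limit set of its group. Its edges are the {\bf tree edges}, together with the $H$-translates of one further edge from $N$ to $N'$. We call these further edges {\bf wires}, and use the same word for the corresponding translates of $(\eta,\xi)$. The contacts are as follows.
\begin{itemize}
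\item The contact of a tree edge is within bounded distance of a horodisc, in the plane of a Fuchsian endpoint, invariant under the edge group.
\item By (\ref{orth}), the contact of a wire is within bounded distance of a translate of a ray in $(\eta,\xi)$ ending at $\xi$.
\end{itemize}

Let $\sys(\rho)$ be the infimum of the translation lengths of elements not conjugate into an edge group.

\begin{lemma}\label{start}
For suitable $j$ and $D$, the configuration $\CC(1,1)$ is $(\lambda,3.1)$-regular for some $\lambda$, and $\sys(\rho_{1,1})>0$.
\end{lemma}

\noindent{\bf Proof:} Let $j\to\infty$, and let $D=D_j\to\infty$ fast enough that the contacts of caps recede into the horoballs at both of their ends. We find the pictures.

If the edge of a cap is visible, then no other edge is visible at either end.

At $\Delta$, the remaining contacts lie in the standard horoballs of $PSL_2(\mathbb Z)$, enlarged by a fixed amount, at cusps equivalent to $\infty$ or $0$. The horoballs at $u/v$ and $u'/v'$ are at distance $2\log|uv'-u'v|+O(1)$. This determinant is $0$ or $\pm1$ modulo $k$. Hence at most two of these edges are visible, and two visible edges form a translate of the pair at $\infty$ and $0$.

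At $N$, the remaining contacts are near translates of an $x_0$-invariant horodisc $Y$ and of a ray $r$ ending at $\alpha$. Fix $R$. The elements of $P_0$ that bring $Y$ within $R$ of $Y\cup r$ either fix $\infty$ or lie in finitely many double cosets of $\langle x_0\rangle$. By the choice of $P^j$, those in $N$ belong to $\langle x\rangle$ once $j$ is large. The elements that bring $r$ within $R$ of itself either fix $\alpha$ or lie in a finite set. Those in $N$ are trivial once $j$ is large. So at most one tree edge and one wire are visible at $N$. If both are, they belong to one translate of the triangle $\Delta,N,N'$. The same holds at $N'$.

Thus every picture is as in Lemma \ref{small}, and Lemma \ref{ltg} applies. The vertices of a picture lie in distinct $H$-orbits. So for large $j$ an element of translation length at most $1$ fixes a vertex: it moves some point of $Z$ by a bounded amount, and hence takes visible vertices to visible vertices. In the vertex groups, non-peripheral elements have lengths bounded below, by Proposition \ref{seed}(b) and geometric finiteness. $\Box$

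\medskip
We now fix $j$ and $D$ so that this lemma and (\ref{corner}) hold.

\medskip
\noindent{\bf Summary of Notation:}
\begin{itemize}
\item $P$ -- a fibered group preserving $V$, with fiber group $N$ and limit set $\Lambda$;
\item $F=\langle a,b\rangle$ -- generated by parabolics of level $1$ that fix $\alpha$ and $\beta$;
\item $\theta$ -- the action of $P$ on $E=V^\perp$;
\item $T\subset E$ -- the directions of $\iota V$ normal to the wire;
\item $\rho_{w,w'}$ -- the representation in which $w\alpha$ at $N$ is matched with $w'\alpha$ at $N'$.
\end{itemize}

\section{Adding Circles to the Limit Set}

\subsection{States}

We record the circles that are to be added later as extra vertices of the configuration.

A {\bf framed circle} is a pair $\Pi\subset U$ of Lorentzian subspaces of dimensions $3$ and $5$. Its circle is the boundary of $\Pi$. A framed circle $(\Pi',U')$ is {\bf attached} to $U$ along a geodesic $\gamma\subset U$ if
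\[ U'=\gamma\oplus T',\qquad\Pi'=\gamma\oplus\R v,\qquad v\in T'\subset U^\perp . \]
We call $\R v$ its direction, $(T',\R v)$ its frame, and the ends of $\gamma$ its attaching points. It is a {\bf child} of $(\Pi,U)$ if $\gamma\subset\Pi$.

A {\bf root} at $N$ is a framed circle that, in the coordinates in which $N$ has limit set $\Lambda$, is attached to $V$ along $(a^l\beta,a^{l'}\beta)$ for some $l\neq l'$. We also allow $H$-translates of these. Roots at $N'$ are defined in the same way. A {\bf forest} is a finite set of roots, all at $N$ or all at $N'$, together with finitely many of their descendants. On each circle, its own attaching points and those of its children are required to be distinct.

\begin{defn}
A {\bf state} is a triple $(w,w',\FF)$, where $\FF$ is a forest and each of $w,w'$ is either empty or a reduced word ending in a power of $b$. Let $\CC$ be $\CC(w,w')$ with the $H$-translates of $\FF$ added. We require that $\CC$ be $(\lambda,s)$-regular for some $\lambda$ and some $3\leq s<13/4$, and that $\sys(\rho_{w,w'})>0$.
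\end{defn}

For $\rho=\rho_{w,w'}$ let $L(\rho)$ be the closure of the union of the sets at tree vertices. Put
\begin{gather*}
y_h=\rho(h)^{-1}o,\qquad t_h=1-|y_h|^2\asymp e^{-d(o,y_h)},\\
Q(\rho)=\sum_{h\in H}t_h^{13/4},\qquad \size(\sigma)=\sup_{h\in H}\diam\rho(h)\sigma .
\end{gather*}
By (R2) and (R3), at most $Ae^{sr}$ elements move $o$ by at most $r$, where $A$ depends only on $\lambda$ and $s$. Hence $Q(\rho)<\infty$, and $\rho$ is discrete and faithful with limit set $L(\rho)$.

\begin{lemma}\label{curve}
For every state there is an equivariant continuous surjection $c:\partial H\to L(\rho)$.
\end{lemma}

\noindent{\bf Proof:} The boundary of each vertex group maps equivariantly onto its limit set, by Proposition \ref{seed}(c) or because the group is Fuchsian. The two ends of a peripheral subgroup go to its parabolic point. For a finite subtree $\mathcal T$ containing $\Delta$, define $c_{\mathcal T}$ by these maps at the vertices of $\mathcal T$. Make it constant on each arc cut off by an edge leaving $\mathcal T$. It is continuous.

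Let $v_0=\Delta,v_1,v_2,\dots$ be a geodesic in the tree. A wire joins vertices at tree distance $2$, so $d_Z(o,K_{v_i})\geq i/2$. By (R1), $\diam\Lambda_{v}\leq Ae^{-d_Z(o,K_v)/\lambda}$. Therefore
\begin{equation}\label{chain}
\sum_{i\,:\,d_Z(o,K_{v_i})\geq R}\diam\Lambda_{v_i}\ \leq\ \epsilon_\lambda(R),\qquad \epsilon_\lambda(R)\to0\text{ as }R\to\infty .
\end{equation}
Consecutive sets meet, and only finitely many pieces come within $R$ of $o$. So the maps $c_{\mathcal T}$ converge uniformly as $\mathcal T$ exhausts the tree. The limit is the required map. $\Box$

\begin{lemma}\label{rotate}
In a state, rotate one framed circle and its descendants by an element of $SO(U^\perp)$, where $U$ is the subspace to which it is attached. If the rotation is close enough to the identity, the result is a state, and sizes change by arbitrarily little.
\end{lemma}

\noindent{\bf Proof:} Take a sequence of rotations tending to the identity. They fix the attaching geodesic pointwise, and the contact lies within bounded distance of that geodesic. So every picture of the perturbed configurations is a picture of the original one, and Lemma \ref{ltg} applies. A circle whose diameter stays bounded below is visible from $o$, which gives the statement about sizes. $\Box$

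\subsection{Absorbing the roots}

\begin{prop}\label{absorb}
Let $(w,w',\FF)$ be a state with roots at $N$, representation $\rho$ and boundary map $c$. Let $\epsilon>0$. There is a state $(\tilde w,w',\tilde\FF)$, with roots at $N'$, representation $\tilde\rho$ and boundary map $\tilde c$, such that:
\begin{itemize}
\item[(a)] $\tilde\FF$ is obtained from $\FF$ by deleting the roots and moving the other circles by isometries $\epsilon$-close to the identity. Their sizes increase by less than $\epsilon$.
\item[(b)] $\tilde\rho$ is $\epsilon$-close to $\rho$ on a fixed generating set, $|Q(\tilde\rho)-Q(\rho)|<\epsilon$, and $\sys(\tilde\rho)>\sys(\rho)-\epsilon$.
\item[(c)] $\sup|\tilde c-c|\leq\max\size(\sigma)+\epsilon$, the maximum being over the roots $\sigma$ of $\FF$.
\item[(d)] Each root lies in the $\epsilon$-neighborhood of $L(\tilde\rho)$. The set $L(\tilde\rho)$ lies in the $\epsilon$-neighborhood of the union of $L(\rho)$ and the translates of the roots.
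\end{itemize}
The same holds with $N$ and $N'$ exchanged.
\end{prop}

\noindent{\bf Proof:} Use the coordinates in which $N$ has limit set $\Lambda$. Translate the roots $\sigma_1,\dots,\sigma_r$ so that they are attached along $\gamma_i=(a^{l_i}\beta,a^{l_i'}\beta)$.

The wire ends at a rank one parabolic point of the limit set of $N'$. So, seen from points going out along the wire, that limit set converges to the circle of a plane. This plane is spanned by the wire and a fixed line $\R e\subset T$. The line $\R e$ is generic. Translating the wire by $g^{-1}\in N$ changes the frame $(T,\R e)$ to $\theta(g)^{-1}(T,\R e)$.

\medskip
\noindent{\bf Step 1: Choosing the word.} Consider reduced words
\[ w_*=w\,\omega_0\,a^{l_1'-l_1}\,\omega_1\,a^{l_2'-l_2}\cdots a^{l_r'-l_r}\,\omega_r . \]
Each $\omega_i$ has at least three syllables and ends in a power of $b$. The word $\omega_0$ begins with a power of $a$, and the others begin with a power of $b$. We require that the prefix $u_i$ preceding the $i$th displayed power of $a$ have level $l_i$. Then $g_i=u_ia^{-l_i}$ lies in $N$.

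The image of $F\cap N$ is dense in $SO(E)$, being a non-central normal subgroup of a dense subgroup. There are arbitrarily large $m$ with $\theta(a^m)$ and $\theta(b^m)$ close to $1$. Multiplying a word at its two ends by $(b^ma^{-m})^{\pm1}$ or $a^{-m}b^m$ gives it the required first and last letters. This preserves its level and hardly changes its image under $\theta$.

So, choosing the $\omega_i$ in turn, we can make each $\theta(g_i)$ as close as we like to any given rotation. By Lemma \ref{rotate} we may assume that
\begin{equation}\label{frame}
\text{the frame of $\sigma_i$ is }\theta(g_i)^{-1}(T,\R e).
\end{equation}

A {\bf corner} of $w_*$ is a prefix longer than $w$ that ends where a syllable ends. Number the corners $1,2,\dots$ in order. Call $u_i$ and $u_ia^{l_i'-l_i}$ {\it fixed}, and the other corners {\it moving}. Define $w_m$ by changing the exponents so that the level of the $\nu$th corner increases by $\nu m$ if it is moving, and is unchanged if it is fixed.

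Let $m\to\infty$ along a sequence with $\theta(a^m)\to1$ and $\theta(b^m)\to1$. All exponents after $w$, other than the displayed ones, tend to $\pm\infty$. The image under $\theta$ of each prefix tends to that of the corresponding prefix of $w_*$. Write $g_{i,m}$ for the element corresponding to $g_i$, and put $\rho_m=\rho_{w_m,w'}$.

\medskip
\noindent{\bf Step 2: The new wire.} This is the geodesic $r_m$ from $\tau_{w_m}^{-1}\eta$ to $w_m\alpha$. High powers of $a$ push the complement of a neighborhood of $\alpha$ towards $\alpha$, and likewise for $b$ and $\beta$. Apply this to the two ends of $r_m$, one syllable at a time. We obtain:
\begin{itemize}
\item[(i)] $w_m\alpha\to w\alpha$. So $\rho_m\to\rho$, and $r_m$ converges to the old wire.
\item[(ii)] $g_{i,m}^{-1}r_m\to\gamma_i$. We call this the $i$th {\it visit}.
\item[(iii)] $u^{-1}r_m\to(\alpha,\beta)$ for each moving corner $u$ of $w_m$.
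\end{itemize}
Between consecutive places on this list, $r_m$ makes a single excursion, of depth tending to infinity, into a horoball at a translate of $\alpha$ or $\beta$. After the last corner it runs straight into the horoball at $w_m\alpha$. The levels of the moving corners, and their differences, tend to infinity. Hence only the places (i) and (ii) stay in a compact part of $\HH^n/N$.

By (\ref{frame}), the set at the vertex $g_{i,m}^{-1}N'$ converges to $\sigma_i$. The copy of $\HH^4$ containing its hull converges to the one that frames $\sigma_i$.

\medskip
\noindent{\bf Step 3: The new forest.} Choose an isometry $\phi_{i,m}$ that takes $\Lambda$, with its action of $N$, to the set at $g_{i,m}^{-1}N'$, and takes $\alpha$ to the end of the wire. The set $\{\phi_{i,m}(a^l\beta):l\in\mathbb Z\}$ also converges to $\sigma_i$. Pass to a subsequence along which the maps $\phi_{i,m}|_E$ converge.

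Take a child of $\sigma_i$. Pull its frame back by the limit map to a frame $(T',\R v)$ in $E$. By Lemma \ref{rotate} we may assume that the lines $\R v$, over all children of all roots, are generic and distinct.

For each attaching point $\zeta$ of the child, choose integers $l=l(\zeta,m)$ with $\phi_{i,m}(a^l\beta)\to\zeta$. The point $\zeta$ is not an end of $\gamma_i$. So $|l|$ is comparable to the height of the $i$th visit above the horosphere at $\alpha$, in the half-space model. The ratio of the heights of two visits tends to $0$ or $\infty$. Hence all the integers $l$, and all their differences, tend to infinity in absolute value.

Changing $l$ by $o(|l|)$ does not affect the limit $\zeta$. For any given precision, the integers $l^*$ with $\theta(a^{l^*})$ and $\theta(b^{l^*})$ close to $1$ have bounded gaps. So for any fixed integer $q$ we can arrange that
\[ \theta(b^la^{-l})\to\theta(b^qa^{-q}). \]
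Since $\R v$ is generic, the lines $\theta(b^qa^{-q})\R v$ are distinct for distinct $q$. We can therefore choose $q=q(\zeta)$ so that
\begin{equation}\label{tails}
\text{the lines $\lim\theta(b^la^{-l})\R v$, over all attaching points $\zeta$, are distinct.}
\end{equation}

Replace the child by the $\phi_{i,m}$-image of the root with the two chosen attaching points and the frame $(T',\R v)$. This new root converges to the child. Move its descendants along with it, by isometries tending to the identity. Let $\CC_m$ be the resulting configuration.

\medskip
\noindent{\bf Step 4: The pictures of $\CC_m$.}

\smallskip
\noindent{\bf Case (a):} {\it The points $z_m$ stay at bounded distance from $H\cdot o$.} We may take $z_m=o$, and we work outwards from $\Delta$.

The old tree edges and wires converge, because $\rho_m\to\rho$. At an old vertex of type $N$, the only other visible edges are the translates of the visits, by Step 2. At an old vertex of type $N'$ there are no others, since the new roots are attached at levels tending to infinity.

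The far end of a visit is a vertex whose set converges to a translate of $\sigma_i$. It is seen from deep inside a horoball at a translate of $\alpha$. Apart from the wire, the only edges visible there are those of the new roots made from the children of $\sigma_i$. So the picture is the original configuration $\CC$, with the visits in place of the old roots.

\smallskip
\noindent{\bf Case (b):} {\it The distance from $z_m$ to $H\cdot o$ tends to infinity.} If no edge is visible, Lemma \ref{small} applies. Otherwise there are four possibilities.

{\it A tree edge is visible.} Its horodisc has compact boundary modulo the edge group, so we are going deep into the horoball of a puncture. Wires and the attaching geodesics of roots enter these horoballs only to a bounded depth. The picture has two vertices.

{\it An edge between two circles of the forest is visible.} We are then going out to an attaching point. Since attaching points are distinct, the picture again has two vertices.

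{\it A wire is visible.} At its $N$ end we are near a moving corner or deep in a horoball. At its $N'$ end we are far out along the wire, and far from every visit. No other edge is visible at that end, since the new roots come near the wire only at the visits. So the picture consists of a central set of type $N$ and some planes orthogonal to its copy of $\HH^4$.

Near a moving corner, the visible wires converge to $N$-translates of a single $P$-translate of $(\alpha,\beta)$. By (\ref{corner}) and the normality of $N$ in $P$, the picture is a star.

Deep in the horoball at $\alpha$, the visible wires come from the boundedly many passages of $r_m$ through horoballs at points $u\alpha$, where $u$ is a prefix of $w_m$. The unique element of $N$ taking $\alpha$ to $u\alpha$ is $g=ua^{-\lev u}$. The direction of the corresponding plane tends to $\theta(g_*)^{-1}\R e$, where $g_*$ is formed in the same way from $w_*$. Different passages give different elements $g_*$, because $w_*$ is reduced. Since $\R e$ is generic, the limit directions are distinct, and the picture is a star. The same argument applies at $\beta$.

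{\it The edge of a new root is visible, and no wire is.} At its $N'$ end there are three possible locations.
\begin{itemize}
\item Deep in the horoball at $\alpha$. The directions $\R v$ are distinct.
\item Near one of the geodesics $a^l(\alpha,\beta)$. Here (\ref{corner}) applies, because the levels $l$ drift apart.
\item Deep in the horoball at $\beta$. The element $b^la^{-l}\in N$ takes $a^l\beta$ to $\beta$, so the directions are distinct by (\ref{tails}).
\end{itemize}
We are far from the visits, so no child of these roots is visible. In each case the picture is a star.

\smallskip
The constants of all these stars depend only on data fixed before $m\to\infty$. By Lemma \ref{ltg}, the $\CC_m$ are $(\lambda',s')$-regular for large $m$, with fixed $\lambda'$ and fixed $s'<13/4$.

\medskip
\noindent{\bf Step 5: The estimates.} A translate of a circle of the new forest whose diameter stays bounded below is visible from $o$. By Case (a), it converges to a translate of the corresponding old circle. This proves (a).

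Case (a) also shows that the elements moving $o$ by at most a given amount lie in a finite set independent of $m$. Together with the uniform bound $Ae^{s'r}$, this gives $Q(\rho_m)\to Q(\rho)$.

Suppose that $h_m$ is not conjugate into an edge group and has $\rho_m$-length at most $\sys(\rho)-\epsilon$. It moves some $z_m$ by a bounded amount. In Case (a), a subsequence of the $h_m$ is conjugate to one fixed element, which contradicts $\rho_m\to\rho$. In Case (b), some visible vertex is the only visible one in its orbit, so $h_m$ fixes it. But lengths in the vertex groups do not depend on $m$. This proves (b).

Let $c_m$ be the boundary map of $\rho_m$. Choose $R$ so that the bound (\ref{chain}) is less than $\epsilon/10$ for $\CC$ and for all the $\CC_m$. Let $\mathcal T$ be a finite subtree containing all tree vertices within $R+1$ of $o$ in $\CC$. The maps $c_{m,\mathcal T}$ converge uniformly to $c_{\mathcal T}$.

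For large $m$, a tree vertex of $\CC_m$ within $R$ of $o$ either lies in $\mathcal T$ or is the far end of a visit at a vertex of $\mathcal T$. In the second case its set is close to a translate of a root. Such a vertex is of type $N'$ and lies within tree distance $2$ of $\mathcal T$. So a geodesic leaving $\mathcal T$ contains at most one of them. By (\ref{chain}),
\[ |c_m-c_{m,\mathcal T}|\leq\max\size(\sigma_i)+\epsilon/10+o(1),\qquad |c-c_{\mathcal T}|\leq\epsilon/10 . \]
This proves (c). It also shows that each value of $c_m$ is close either to a value of $c$ or to a translate of a root. With Step 2, this proves (d). Take $\tilde w=w_m$ for large $m$. The argument is symmetric in $N$ and $N'$. $\Box$

\begin{lemma}\label{first}
There is a state whose forest consists of one root.
\end{lemma}

\noindent{\bf Proof:} Take $w=w'=1$ and a generic line $\R v\neq\R e$ in $E$. Attach a root at $N$ along $(a^{m+1}\beta,a^{2m+2}\beta)$, with a fixed frame of direction $\R v$. Let $m\to\infty$ with $\theta(a^m),\theta(b^m)\to1$. The picture at $o$ is $\CC(1,1)$. The other pictures have at most two vertices or are stars, as in Case (b) above. In the horoball at $\alpha$ the directions are $\R e$ and $\R v$. In the horoball at $\beta$ they are $\theta(ba^{-1})\R v$ and $\theta(b^2a^{-2})\R v$. Apply Lemmas \ref{start} and \ref{ltg}. $\Box$

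\section{Proof of Main Theorem}

\subsection{Growing the forest}

Fix a state. A {\bf leaf} is a circle of the forest with no children. A {\bf marked point} is a point of a leaf other than its attaching points.

A marked point $\zeta$ has a neighborhood that meets no set of the configuration except its leaf. Indeed, the pieces other than the leaf form a quasiconvex set. By (R1), a ray to $\zeta$ in the plane of the leaf leaves every bounded neighborhood of that set. In particular $\zeta$ lies in $\Omega=\Sph^{n-1}\setminus L(\rho)$, where $H$ acts freely and properly discontinuously. Distinct marked points lie in distinct orbits.

Let $\zeta_1,\dots,\zeta_r$ be marked points, repetitions allowed. Round circles $\chi_i\ni\zeta_i$ are in {\bf general position} if:
\begin{itemize}
\item $\chi_i$ meets $X(\CC)$ only at $\zeta_i$, and is not tangent to the leaf there;
\item $\chi_i\cap\chi_j\subset\{\zeta_i\}$ for $i\neq j$;
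\item $\chi_i\cap\rho(h)\chi_j=\emptyset$ for all $i,j$ and all $h\neq1$.
\end{itemize}

\begin{lemma}\label{grow}
Let the $\chi_i$ be in general position, and let $\epsilon>0$. We can enlarge the forest, keeping a state, by adding for each $i$ a chain of four successive descendants of the leaf through $\zeta_i$. The first three have size less than $\epsilon$. The fourth is $\epsilon$-close to $\chi_i$ and has size less than $\size(\chi_i)+\epsilon$.
\end{lemma}

\noindent{\bf Proof:} Let $(\Pi,U)$ be a framed circle, $\gamma\subset\Pi$ a geodesic, and $\gamma\oplus\R v$ any plane through $\gamma$, with $v\perp\gamma$. This plane can be reached in two generations. Let $\gamma\oplus\R v'$, with $v'\perp\gamma$, be a plane containing $o$. Choose the frame of a first child along $\gamma$ orthogonal to $U$, $v$ and $v'$; there is room, since $n+1\geq11$. Then $\R v$ is an allowed direction for a child of that child. The diameter of the intermediate circle equals the distance between the ends of $\gamma$.

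Choose small balls about the marked points. Their translates should be disjoint and of diameter less than $\epsilon$. Each ball should meet only the leaf and those $\chi_j$ that pass through its center, among all sets of $\CC$ and all translates of the $\chi_j$.

Take one point of the leaf and one point of $\chi_i$, at the same small distance from $\zeta_i$. The circle through these two points and $\zeta_i$ is small, because the leaf and $\chi_i$ are not tangent. Pass from the leaf to this circle in two generations, and from it to $\chi_i$ in two more. The three intermediate circles lie in the chosen ball.

Now perturb the new circles slightly, one at a time, parents first. Move the attaching points along the parent, away from earlier attaching points and from the other circles chosen so far, including the leaves. Then move the direction so that the new circle misses those other circles. Each of them excludes at most a one-parameter family of directions, in a sphere of dimension $n-5$. The remaining disjointness conditions persist, by compactness and proper discontinuity.

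Apply Lemma \ref{attach} once for each generation. A new circle meets the closure of all the other sets present only at its attaching points. Near these points the other sets reduce to the parent. Put the attaching points at $0$ and $\infty$. The new circle becomes a line, and the other sets miss an open double cone about it. This gives (\ref{apart}), uniformly because there are finitely many orbits. Finally, size is continuous on circles contained in $\Omega$. $\Box$

\medskip
The rotations that fix a point $\zeta$ act transitively on the circles through $\zeta$ of a given diameter $d<2$. These circles form a manifold of dimension $2n-5$. A {\bf random circle} is one drawn from its invariant probability measure. For $y\neq\zeta$ in the closed ball and small $\epsilon$,
\begin{equation}\label{prob}
\mathbb P\big(\dist(y,\chi)\leq\epsilon|y-\zeta|\big)\leq A\epsilon^{n-3},
\end{equation}
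with $A$ uniform for $d$ bounded away from $2$. To see this, fix $\chi$ and rotate $y$. The relevant part of $\chi$ is covered by $O(1/\epsilon)$ balls of radius $2\epsilon|y-\zeta|$. If one of them meets the orbit of $y$, that orbit is an $(n-2)$-sphere of radius comparable to $|y-\zeta|$.

Independent random circles through marked points are almost surely in general position. By (\ref{prob}), such a circle misses, away from its marked point, any given set of Hausdorff dimension less than $n-3$. This applies to $X(\CC)$ and to the translates of the circles chosen before it. If it meets its own translate by $h\neq1$, it contains three distinct points $\zeta,z,\rho(h)z$. Such circles form a family of dimension at most $n-1<2n-5$.

\subsection{Circles of small size}

For $z,z'$ on the sphere,
\begin{equation}\label{mob}
|\rho(h)z-\rho(h)z'|=\frac{t_h\,|z-z'|}{|z-y_h|\,|z'-y_h|}.
\end{equation}
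In particular $\diam\rho(h)Y\leq2t_h/\dist(y_h,Y)$ for every subset $Y$ of the sphere. Let
\[ \DD(\rho)=\{z\in\Sph^{n-1}:\ |z-y_h|^2\geq t_h\text{ for all }h\in H\} \]
be the set of points at which no element expands. It is compact, and depends upper semicontinuously on $\rho$. Put $p=27/4$, so that $13/2<p<n-3$. Define
\[ \Phi_\delta(Y)=\sum_{h\,:\,t_h\leq36\delta^2}\left(\frac{t_h}{\dist(y_h,Y)}\right)^p . \]

Given constants $Q_0$ and $M$, call a state with finitely many marked points {\bf $\delta$-dense} if:
\begin{itemize}
\item $Q(\rho)<Q_0$, and the forest consists of roots;
\item each point of $\DD(\rho)$ is at distance less than $\delta$ from a marked point;
\item $\Phi_\delta(\zeta)<M\delta^{1/4}$ for each marked point $\zeta$.
\end{itemize}

\begin{lemma}\label{round}
Let $M$ be large in terms of $Q_0$ and $n$. There is $A_0=A_0(M,n)$ with the following property. Given a $\delta$-dense state with $\delta\leq1/4$, one application of Lemma \ref{grow} and four of Proposition \ref{absorb} give a $\delta/2$-dense state whose roots have size at most $A_0\delta^{1/27}$. The five parameters $\epsilon$ may be taken arbitrarily small.
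\end{lemma}

\noindent{\bf Proof:} Below, $A$ denotes constants that depend only on $n$. Let $\{z_i\}$ be a finite $\delta/8$-net in $\DD(\rho)$. For each $i$ choose a marked point $\zeta_i$ within $\delta$ of $z_i$. Let $\chi_i$ be a random circle of diameter $2\delta$ through $\zeta_i$, and let $\zeta_i'$ be a uniformly distributed point on $\chi_i$. Let $G_i$ be the event
\[ |\zeta_i'-z_i|<\delta/4,\qquad|\zeta_i'-\zeta_i|>\delta/8 . \]
On $G_i$ the density of $\zeta_i'$ is comparable to $\delta^{1-n}$. So $\mathbb P(G_i)\geq1/A$, and since $p<n-1$,
\[ \mathbb E\big[1_{G_i}\Phi_{\delta/2}(\zeta_i')\big]\leq A\delta^{-p}\sum_{t_h\leq9\delta^2}t_h^p\leq A\,\delta^{p-13/2}Q_0=A\,Q_0\,\delta^{1/4}. \]
By (\ref{prob}) and $p<n-3$,
\[ \mathbb E\,\Phi_\delta(\chi_i)\leq A\,\Phi_\delta(\zeta_i)\leq AM\delta^{1/4}. \]
Take $M$ to be a large multiple of $Q_0$. By Markov's inequality, with positive probability $G_i$ holds and
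\[ \Phi_{\delta/2}(\zeta_i')<M(\delta/2)^{1/4},\qquad\Phi_\delta(\chi_i)\leq AM\delta^{1/4}. \]
Make such choices for all $i$, with the circles in general position.

If $t_h\leq36\delta^2$, then $\diam\rho(h)\chi_i\leq2(AM\delta^{1/4})^{1/p}$, and $1/(4p)=1/27$. If $t_h>36\delta^2$, then $|y_h-z_i|>6\delta$ because $z_i\in\DD(\rho)$. Since $\chi_i$ lies within $3\delta$ of $z_i$, we have $\dist(y_h,\chi_i)^2\geq t_h/4$. So (\ref{mob}) gives $\diam\rho(h)\chi_i\leq8\delta$. This bounds $\size(\chi_i)$ as required.

Apply Lemma \ref{grow}, and mark a point close to $\zeta_i'$ on the last circle of each chain. Every point of $\DD(\rho)$ is within $3\delta/8$ of some $\zeta_i'$. Now apply Proposition \ref{absorb} four times, carrying the marked points along. The marked circles become the roots.

It remains to see that the strict inequalities survive when the parameters are small. For $Q$ and for sizes this is part of Proposition \ref{absorb}. For the density of the marked points it follows from upper semicontinuity of $\DD$.

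Consider $\Phi_{\delta/2}$. In each of the four steps the marked circles are not roots. So the marked points lie outside the closure of the union of $L(\rho)$ and the translates of the roots. The orbit of $o$ lies in the convex hull of the limit set. By Proposition \ref{absorb}(d), it therefore stays at a definite distance from the marked points as $\epsilon\to0$. The terms of $Q$ converge and so does their sum, so the tails of $\sum t_h^p$ are uniformly small. Each term of $\Phi_{\delta/2}$ is upper semicontinuous. Hence so is the sum. $\Box$

\subsection{Passing to the limit}

\begin{theorem}\label{main}
Let $n\geq 10$. There are a closed orientable surface $\Sigma$, a multicurve $\mu\subset\Sigma$ and a discrete faithful representation $\rho$ of $H=\pi_1(\Sigma)$ in $SO_0(n,1)$ with these properties.
\begin{enumerate}
\item The orbit map $H\to\HH^n$ extends continuously to $\partial H=\Sph^1$, and the extension $c:\Sph^1\to\Sph^{n-1}$ is onto.
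\item Non-trivial elements carried by $\mu$ are parabolic. All other non-trivial elements are loxodromic, with translation lengths bounded away from zero.
\item The Poincar\'e series of $\rho(H)$ converges at the exponent $13/4$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof:} Start with the state of Lemma \ref{first}, and mark a point on its root. Choose finitely many circles through this point, in general position, whose union is $1/8$-dense in the sphere. Apply Lemma \ref{grow}, mark enough points on the resulting leaves, and apply Proposition \ref{absorb} four times. For large enough $Q_0$ and $M$ the result is a $1/4$-dense state.

Lemma \ref{round} now gives $2^{-i}$-dense states for all $i\geq2$. Write $\rho_i$, $c_i$ and $Y_i$ for their representations, boundary maps and sets of marked points. We choose the parameters $\epsilon$ to decrease so fast that the following hold.
\begin{itemize}
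\item The $\rho_i$ converge to a representation $\rho$, and $\sys(\rho_i)\geq\sys(\rho_2)/2$.
\item For each $i$, the set $\DD(\rho)$ lies within $2^{-i}$ of $Y_i$. This is possible because the condition holds on a neighborhood of $\rho_i$.
\item $\sup|c_{i+1}-c_i|=O(2^{-i/27})$. This follows from Proposition \ref{absorb}(c), since we absorb first the roots of the $i$th state and then three generations of arbitrarily small size.
\item $Y_i$ lies within $O(2^{-i/27})$ of $c_{i+1}(\Sph^1)$, by Proposition \ref{absorb}(c) and (d).
\end{itemize}

The maps $c_i$ converge uniformly to a continuous $\rho$-equivariant map $c$. It is not constant, since all the $c_i$ agree on $\partial\Delta$. By Fatou's lemma $Q(\rho)\leq Q_0$. This proves (3), and shows that $\rho$ is discrete with finite kernel. As $H$ is torsion-free, $\rho$ is faithful. Translation length is continuous, and the vertex groups only change by convergent conjugations. This proves (2).

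The second and fourth properties give $\DD(\rho)\subset c(\Sph^1)$. Suppose that $z\notin c(\Sph^1)$. The set $c(\Sph^1)$ is closed and invariant, so it contains the limit set. Thus the points $y_h$ stay away from $z$, and the derivatives $t_h/|z-y_h|^2$ tend to zero. Choose $h$ for which this derivative is largest. By the chain rule $\rho(h)z\in\DD(\rho)$. Invariance then gives $z\in c(\Sph^1)$, a contradiction. So $c$ is onto.

Finally, let $h_i\to u\in\partial H$. Pass to a subsequence such that $h_i\to u$ on the complement of a point $u^-\in\partial H$. We may also assume that $\rho(h_i)\to z$ on the complement of a point $z^-\in\Sph^{n-1}$, where $z=\lim\rho(h_i)o$. Choose $u'\neq u^-$ with $c(u')\neq z^-$. Then
\[ c(u)=\lim c(h_iu')=\lim\rho(h_i)c(u')=z . \]
So $c$ extends the orbit map continuously, and (1) follows. $\Box$

\section{Consequences}

In $\HH^3$, a finitely generated group whose limit set is the whole sphere has critical exponent $2$ and acts ergodically on the sphere. This follows from tameness \cite{CG} and \cite{canary}. Our groups share with the fiber groups of \cite{CT} a sphere-filling Cannon--Thurston map and bounded geometry, but their measure theory is very different.

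\begin{cor}
For the groups of Theorem \ref{main}, the limit set is $\Sph^{n-1}$, while the conical limit set has Hausdorff dimension at most $13/4$. The action on $\Sph^{n-1}$ is totally dissipative for Lebesgue measure: the compact nowhere dense set $\DD(\rho)$ is a fundamental domain up to null sets.
\end{cor}

\noindent{\bf Proof:} The conical limit set has dimension equal to the critical exponent \cite{BJ}. The set of points at which $\rho(h)$ expands has measure $O(t_h^{(n-1)/2})$, and $(n-1)/2>13/4$. By the Borel--Cantelli lemma, almost every point is expanded by only finitely many elements. So almost every orbit meets $\DD(\rho)$.

Two distinct translates of $\DD(\rho)$ meet in a subset of a round $(n-2)$-sphere, which is a null set. The interior of $\DD(\rho)$ would lie in the domain of discontinuity, which is empty. $\Box$

\medskip
The bound $n\geq10$ comes mainly from the inequalities $2s<p<n-3$, where $s$ is slightly more than the dimension $3$ of the sphere containing $\Lambda$. The parabolics along $\mu$ supply the translations $\tau_w$ by which we perturb. We do not know whether a purely loxodromic surface group, or a surface subgroup of a cocompact lattice, can have a sphere-filling Cannon--Thurston map when $n\geq4$.

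\end{document}
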